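\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathbb{M}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lim}{Lim}

\begin{document}

\title[Coarse embeddings without uniform embeddings.]{Coarse embeddability does not imply uniform embeddability.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every infinite dimensional separable Banach space $X$ coarsely embeds into some separable Banach space $Y$ into which it does not uniformly embed. This answers in the negative the question of whether coarse and uniform embeddability are equivalent for Banach spaces. For $X=\ell_2$, the space $Y$ can be taken reflexive and without a uniform copy of the unit ball of $X$. In contrast, the two notions are equivalent when the target is a superreflexive space containing its square, such as $\ell_p$ or $L_p$ for $1<p<\infty$. We also show that a coarse embedding of a separable space into any infinite dimensional Banach space can be replaced by a continuous one with uniformly continuous inverse, which removes the minimality assumption from a theorem of Braga.
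\end{abstract}

\maketitle

\section{Introduction.}

This paper compares the small scale and the large scale geometry of Banach spaces. To a map $f:(M,d)\to(N,\partial)$ between metric spaces one attaches the moduli
\begin{align*}
\omega_f(t)&=\sup\{\partial(f(x),f(y))\mid d(x,y)\leq t\},\\
\rho_f(t)&=\inf\{\partial(f(x),f(y))\mid d(x,y)\geq t\}.
\end{align*}
A \emph{uniform embedding} is a uniformly continuous map with $\rho_f(t)>0$ for every $t>0$. A map is \emph{coarse} if $\omega_f$ is finite, and it is a \emph{coarse embedding} if, in addition, $\rho_f(t)\to\infty$ as $t\to\infty$. A \emph{strong embedding} is an embedding of both kinds. Uniform and coarse embeddings are both \emph{uncollapsed}, which means that $\rho_f(t)>0$ for some $t>0$. The following question is a basic one in this area (see \cite{Br}, Problem 1.1, and see \cite{Ro2} and \cite{D} for recent accounts).

\begin{problem}\label{mainproblem}
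For Banach spaces $X$ and $Y$, is the existence of a coarse embedding $X\to Y$ equivalent to the existence of a uniform embedding $X\to Y$?
\end{problem}

The answer is positive if $Y$ is a Hilbert space (see \cite{AMM} and \cite{Ra}), and if $Y=\ell_\infty$ (see \cite{Ka3}, Theorem 5.3). B. M. Braga considered targets $Y$ which are \emph{minimal}, i.e., infinite dimensional and isomorphic to a subspace of each of their infinite dimensional subspaces. For those, he proved that a uniform embedding $X\to Y$ yields a strong embedding, and that a coarse embedding $X\to Y$ yields a continuous coarse embedding with uniformly continuous inverse (see \cite{Br}, Theorem 1.2). C. Rosendal extended the first statement as follows: if $Y\oplus Y$ isomorphically embeds into $Y$, and there is an uncollapsed uniformly continuous map $X\to Y$, then $X$ strongly embeds into $Y$ (see \cite{Ro1}, Theorem 1.16).

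None of these results for general targets produces a uniformly continuous map out of a coarse one, and two known results show that this is delicate. N. Kalton constructed separable spaces $X$ and $Y$ such that $X$ coarse Lipschitz embeds into $Y$, but not by a uniformly continuous map (see \cite{Ka4}, Theorem 8.8). A. Naor constructed a Lipschitz map on a net of a Banach space which is not at bounded distance from any uniformly continuous map defined on the whole space (see \cite{N}). Neither statement excludes arbitrary uniform embeddings. Our main result does so, and for every infinite dimensional separable domain.

\begin{theorem}\label{main}
Let $X$ be an infinite dimensional separable Banach space. There exists a separable Banach space $Y$ such that $X$ coarsely embeds into $Y$, but no uniformly continuous map $X\to Y$ is uncollapsed. In particular, $X$ does not uniformly embed into $Y$, and no coarse embedding $X\to Y$ is uniformly continuous.
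\end{theorem}

Braga also asked whether a coarse embedding of $X$ into $Y$ yields at least a uniform embedding of the closed unit ball $B_X$ (see \cite{Br}, Problem 5.3). This fails already for the classical spaces. Below, $\mathcal F(N)$ is the Lipschitz free space over $N$.

\begin{theorem}\label{balls}
\leavevmode
\begin{enumerate}[(i)]
\item Let $X$ be an infinite dimensional Banach space such that $B_X$ uniformly embeds into $\ell_2$, for instance $X=\ell_p$ or $X=L_p$ with $1\leq p<\infty$. Then $X$ coarsely embeds into a separable reflexive space into which $B_X$ does not uniformly embed.
\item Let $N$ be a net in $c_0$. Then $c_0$ coarse Lipschitz embeds into $\mathcal F(N)$, but $B_{c_0}$ does not uniformly embed into $\mathcal F(N)$.
\end{enumerate}
\end{theorem}

When $N$ is the integer grid, the target in (ii) is the space which B. Sar\i\ recently showed to be isomorphic to a separable dual (see \cite{S}). The proof of (ii) also strengthens Kalton's theorem that coarsely equivalent separable spaces need not be uniformly homeomorphic (see \cite{Ka4}, Theorem 8.9, and \cite{Br}, Corollary 1.8).

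\begin{cor}\label{equiv}
There exist separable Banach spaces $X$ and $Y$, and a homeomorphism $X\to Y$ which is coarse and has coarse inverse, such that $B_X$ does not uniformly embed into $Y$.
\end{cor}

The counterexamples occupy Sections \ref{seccoarse}, \ref{secTsirelson} and \ref{secell1}. Each target is a sum of spaces $Y_j$, where $Y_j$ is a renorming of a space which does not contain $B_X$ uniformly. A renorming can accommodate any bounded range of scales of $X$, and this is enough for a coarse embedding into the sum. A uniformly continuous map, however, turns out to be almost supported on a fixed finite set of summands along suitable configurations in $X$. These configurations can be taken so fine that the finitely many summands do not separate them.

In Section \ref{secsuper}, we show that the target in Theorem \ref{main} can never be superreflexive.

\begin{theorem}\label{super}
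Every coarse map from a metric space into a superreflexive Banach space is at bounded distance from a uniformly continuous map.
\end{theorem}

\begin{cor}\label{supercor}
Let $Y$ be a superreflexive space which contains an isomorphic copy of $Y\oplus Y$, for instance a minimal superreflexive space, or $L_p$ with $1<p<\infty$. For a Banach space $X$, the existence of a coarse, of a uniform, and of a strong embedding into $Y$ are equivalent.
\end{cor}

Finally, in Section \ref{secinverse}, we remove minimality from the second half of Braga's theorem. A Banach space which coarsely embeds into a minimal space is separable, so the next result contains that statement. By Theorem \ref{main}, continuity cannot be improved to uniform continuity in it.

\begin{theorem}\label{inverse}
Let $(M,d)$ be a separable metric space, and let $Y$ be an infinite dimensional Banach space. Every coarse map $M\to Y$ is at bounded distance from a continuous map $F$ such that
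$$\|F(x)-F(y)\|\geq\min\{1,d(x,y)\},\quad\text{for all }x,y\in M.$$
In particular, if $M$ coarsely embeds into $Y$, then it does so by a homeomorphic embedding with uniformly continuous inverse.
\end{theorem}

We do not decide whether uniform embeddability implies coarse embeddability for targets which do not contain their squares, nor whether Problem \ref{mainproblem} has a positive answer for all minimal targets (see Problems \ref{probconverse} and \ref{probminimal}).

\section{Background and notation.}\label{background}

\subsection{Banach space theory.}

All spaces are real, and $t_+=\max\{t,0\}$. A \emph{probability vector} is a nonnegative element of $\ell_1$ of norm one. Let $Z$ be a Banach space with a normalized $1$-unconditional basis, viewed as a space of sequences. The sum $Y=(\oplus_jY_j)_Z$ of Banach spaces $Y_j$ consists of the sequences $y=(y_j)_j$, $y_j\in Y_j$, for which $(\|y_j\|)_j\in Z$, with the norm $\|y\|=\|(\|y_j\|)_j\|_Z$. Thus
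$$\sup_j\|y_j\|\leq\|y\|\leq\sum_j\|y_j\|.$$
The sum is reflexive if $Z$ and all the $Y_j$ are. We write $P_I$ for the projection onto the coordinates in $I\subset\N$, and we put $P_N=P_{[1,N]}$ and $R_N=\mathrm{Id}-P_N$. The coordinates of a map $f$ into $Y$ are denoted by $f_j$.

Let $T$ be the Tsirelson space of Figiel and Johnson. Its dual $T^*$ is reflexive and has a normalized $1$-unconditional basis. There is a constant $C_T$ such that, for every $n\in\N$,
\begin{equation}\label{tsirelson}
\Big\|\max_{i\leq n}|z_i|\Big\|\leq C_T\max_{i\leq n}\|z_i\|,
\quad\text{if $z_1,\ldots,z_n\in T^*$ are supported in $(n,\infty)$.}
\end{equation}
For disjointly supported vectors, this is the dual form of the theorem of Casazza and Odell that the norm of $T$ is equivalent to Johnson's modified Tsirelson norm (see \cite{CO}, and \cite{CS}, Chapter V). The general case follows by assigning each coordinate to one index $i$ attaining the maximum.

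By Lozanovskii's factorization theorem (see \cite{L}), each probability vector $p$ is a pointwise product of nonnegative sequences,
\begin{equation}\label{loz}
p=u(p)\,v(p),\qquad \|u(p)\|_{T^*}\leq1,\qquad\|v(p)\|_T\leq2.
\end{equation}
We fix such a factorization for each $p$, with $u(p)$ vanishing outside the support of $p$.

If $X$ has finite cotype, there are $q\in[2,\infty)$ and $c>0$ such that
\begin{equation}\label{cotype}
\max_\pm\Big\|\sum_{i=1}^k\pm x_i\Big\|\geq c\Big(\sum_{i=1}^k\|x_i\|^q\Big)^{1/q}\geq c\,k^{1/q-1}\sum_{i=1}^k\|x_i\|,
\end{equation}
for all $x_1,\ldots,x_k\in X$. Otherwise, $X$ contains a $2$-isomorphic copy of each $\ell_\infty^n$ (see \cite{MP}).

\subsection{Nonlinear embeddings.}

If $f$ is defined on a convex subset of a Banach space, subdividing segments gives
\begin{equation}\label{chain}
\omega_f(t)\leq(1+t/\delta)\,\omega_f(\delta),\quad\text{for all }t\geq0,\ \delta>0.
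\end{equation}
The map $f$ is a \emph{coarse Lipschitz embedding} if $\omega_f(t)\leq Lt+L$ and $\rho_f(t)\geq t/L-L$, for some $L>0$ and all $t$. We denote by $\rad:X\to B_X$ the radial retraction, which is $2$-Lipschitz.

A function $D$ on $S\times S$ is of \emph{negative type} if $D(s,s')=\|\varphi(s)-\varphi(s')\|^2$ for some map $\varphi$ from $S$ into a Hilbert space. Such functions form a convex cone which is closed under pointwise limits, and which contains $\|h(s)-h(s')\|_1$ for every $h:S\to\ell_1$ (see \cite{BL}, Chapter 8).

\begin{lemma}\label{expanders}
There is a constant $C_0$ with the following property. If $X$ does not have finite cotype, there are finite sets $V_m\subset B_X$, $m\in\N$, with barycenter $0$, such that $\|v-v'\|\geq1/2$ for at least half of the pairs $(v,v')\in V_m^2$, and
\begin{equation}\label{poincare}
\frac1{|V_m|^2}\sum_{v,v'\in V_m}\|h(v)-h(v')\|_1\leq C_0\,\omega_h(1/m),\quad\text{for all }h:V_m\to L_1.
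\end{equation}
If $X=c_0$, the sets $V_m$ can be supported on pairwise disjoint sets of coordinates.
\end{lemma}

\begin{proof}
Fix a sequence of expander graphs of bounded degree. For an $L_1$-valued map on one of them, the average distance between the images of two vertices is at most $C_0$ times the largest distance between the images of adjacent vertices (see \cite{Os2}, Chapter 4). Pick one of these graphs, $G$, so large that half of the pairs of vertices are at graph distance $d_G\geq m$. With the metric $\min\{1,d_G/m\}$, it embeds isometrically into $\ell_\infty^{|G|}$. Compose with a linear map $J$ into $X$ satisfying $\|a\|/2\leq\|Ja\|\leq\|a\|$, and translate the barycenter to $0$. The resulting set $V_m$ has diameter at most $1$, so it lies in $B_X$. In $c_0$, use disjoint blocks of coordinates.
\end{proof}

Since $\ell_2$ embeds isometrically into $L_1$, the lemma implies the known fact that $X$ has finite cotype whenever $B_X$ uniformly embeds into $\ell_2$.

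\subsection{Means.}\label{means}

A \emph{mean} on a set $S$ is a positive linear functional $\E$ on $\ell_\infty(S)$ with $\E1=1$. We fix a nonprincipal ultrafilter on $\N$, and $\lim_n$ always denotes the limit along it; this is a mean on $\N$. Means $\E_i$ on sets $S_i$ give the iterated mean $\E_1\cdots\E_k$ on $S_1\times\cdots\times S_k$, in which $\E_k$ is applied first. The order matters in general. However, finitely supported means commute, and a mean can be deleted if the function does not depend on its variable.

Given means $\E^m$ on sets $S_m$, $m\in\N$, there is a mean on $\prod_mS_m$ whose $m$-th marginal is $\E^m$ for each $m$. Indeed, fix a point $(o_m)_m$ of the product, and take
$$g\mapsto\lim_r\E^1_{s_1}\cdots\E^r_{s_r}\,g(s_1,\ldots,s_r,o_{r+1},o_{r+2},\ldots).$$

\section{Coarse embeddings into sums of renormed spaces.}\label{seccoarse}

In this section, we construct the targets. The first construction is essentially known; sums of this kind were used by Kalton in \cite{Ka4}.

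\begin{prop}\label{ell1target}
Let $X$ be a separable Banach space. There are spaces $Y_j$, each isomorphic to $\ell_1$, such that $X$ coarse Lipschitz embeds into both $(\oplus_jY_j)_{T^*}$ and $(\oplus_jY_j)_{\ell_1}$. Moreover, there is a bounded linear surjection $(\oplus_jY_j)_{\ell_1}\to X$ with a coarse right inverse.
\end{prop}

\begin{proof}
Pick a bounded operator $Q:\ell_1\to X$ and a map $s:X\to\ell_1$ with $Qs(x)=x$ and $\|s(x)\|_1\leq2\|x\|$. Let $Y_j$ be $\ell_1$ with the norm $\max\{\|Qa\|,2^{-j}\|a\|_1\}$. Let $(\lambda_j)_{j\geq1}$ be the piecewise affine partition of unity on $[0,\infty)$ with nodes $2^j$. So $\lambda_j(2^j)=1$, and $\lambda_j$ vanishes outside $(2^{j-1},2^{j+1})$, except that $\lambda_1=1$ on $[0,2]$. Put $\varphi_j(x)=\lambda_j(\|x\|)s(x)$.

We have $2^{-j}\|\varphi_j(x)\|_1\leq4$. As $\lambda_j$ is $2^{1-j}$-Lipschitz, the map $Q\varphi_j(x)=\lambda_j(\|x\|)x$ is $5$-Lipschitz. For $x,y\in X$, at most four of the differences $\varphi_j(x)-\varphi_j(y)$ are nonzero, and their images under $Q$ add up to $x-y$. Hence, in either sum, $\varphi=(\varphi_j)_j$ satisfies
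$$\tfrac14\|x-y\|\leq\|\varphi(x)-\varphi(y)\|\leq20\|x-y\|+32.$$
On the $\ell_1$-sum, $(a_j)_j\mapsto\sum_jQa_j$ is a bounded operator with right inverse $\varphi$.
\end{proof}

These targets are of no use for $X=\ell_2$, which uniformly embeds into $\ell_1$. We say that a Banach space belongs to the class $\mathcal T$ if it is isomorphic to $(\oplus_nE_n)_{T^*}$ for some finite dimensional spaces $E_n$. The rest of the section proves the following.

\begin{prop}\label{Ttarget}
If $B_X$ uniformly embeds into $\ell_2$, then $X$ coarsely embeds into $(\oplus_jY_j)_{T^*}$, for some spaces $Y_j\in\mathcal T$.
\end{prop}

Such a space $X$ is separable. Fix a dense sequence $(z_i)_i$ in it, and put
$$n(y)=\min\{i\mid\|y-z_i\|\leq2\},\qquad i(x)=\min\{i\mid\|x-z_i\|\leq3\}.$$
The function $n(\cdot)$ is bounded on every set of diameter at most $1$. As in Aharoni's embedding into $c_0$ (see \cite{A}), we use the $1$-Lipschitz functions
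$$\chi_i(y)=\Big(\min\Big\{1,\ 4-\|y-z_i\|,\ \min_{j<i}\|y-z_j\|-2\Big\}\Big)_+,$$
where the last term is omitted for $i=1$. They satisfy $\chi_{i(x)}(x)=1$, and
\begin{equation}\label{active}
\chi_i(y)>0\quad\Longrightarrow\quad\|y-z_i\|<4\ \text{ and }\ i\leq n(y).
\end{equation}
The hypothesis on $B_X$ is used only in the next lemma, which is in the spirit of the good partitions of \cite{Ka4}.

\begin{lemma}\label{location}
There are maps $\psi_i$ from $X$ into the probability vectors, $i\in\N$, with a common modulus of uniform continuity for the norm of $\ell_1$, such that $\psi_i(y)$ is supported in $(n(y),\infty)$ whenever $\|y-z_i\|\leq4$.
\end{lemma}

\begin{proof}
Let $g:B_X\to\ell_2$ be a uniform embedding. It is bounded by \eqref{chain}, so we may assume that $\|g\|\leq1/2$. Adding one coordinate to $g(\rad(y/4))$, we get a uniformly continuous map $\varphi$ from $X$ into the unit sphere of $\ell_2$ which is a uniform embedding on $4B_X$. Pick $\gamma\in(0,1)$ such that, for $y,y'\in4B_X$,
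\begin{equation}\label{gamma}
\|\varphi(y)-\varphi(y')\|\leq3\sqrt\gamma\quad\Longrightarrow\quad\|y-y'\|\leq1.
\end{equation}

For a nonnegative $\mu\in\ell_1$ with $\|\mu\|_1\geq\gamma$, put $t_l=\sum_{j\geq l}\mu_j$, and let $H\mu$ be the result of removing the last $\gamma$ units of mass from $\mu$:
$$(H\mu)_l=(t_l-\gamma)_+-(t_{l+1}-\gamma)_+=\min\{\mu_l,(t_l-\gamma)_+\}.$$
The first formula gives $\|H\mu\|_1=\|\mu\|_1-\gamma$, and the second shows that $H$ preserves order. As in \cite{CT}, it follows that $H$ is nonexpansive. Indeed, with $\nu=\max\{\mu,\mu'\}$,
\begin{align*}
\|H\mu-H\mu'\|_1&\leq\|H\nu-H\mu\|_1+\|H\nu-H\mu'\|_1\\
&=\|\nu-\mu\|_1+\|\nu-\mu'\|_1=\|\mu-\mu'\|_1.
\end{align*}
Let $\mu(y)=(\varphi(y)_l^2)_l$ and $\pi(y)=(\mu(y)-H\mu(y))/\gamma$. Then $\pi(y)$ is a probability vector, and $\|\pi(y)-\pi(y')\|_1\leq4\gamma^{-1}\|\varphi(y)-\varphi(y')\|$.

Let $A_l=\{y\in4B_X\mid\pi(y)_l>0\}$. If $y\in A_l$, then $\sum_{j>l}\varphi(y)_j^2<\gamma$. So $\varphi(A_l)$ is covered by finitely many sets of diameter at most $3\sqrt\gamma$, and, by \eqref{gamma}, $A_l$ is covered by finitely many sets of diameter at most $1$. Hence $n(\cdot)$ is bounded on $z_i+A_l$. Choose positive integers $r_i(1)<r_i(2)<\cdots$ with $r_i(l)>n(y)$ for all $y\in z_i+A_l$. Let $\psi_i(y)$ be the probability vector which gives mass $\pi(y-z_i)_l$ to $r_i(l)$, for each $l$.
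\end{proof}

For $x,y\in X$, and $i=i(x)$, define
$$\kappa(x,y)=\chi_i(y)\sum_n\min\{\psi_i(x)_n,\psi_i(y)_n\}.$$
Then $\kappa(x,x)=1$, and $\kappa(x,y)=0$ if $\|x-y\|\geq7$. The functions $\kappa(x,\cdot)$, $x\in X$, have a common modulus of uniform continuity. We now factor $\kappa$, approximately, through a space in $\mathcal T$. No continuity is required of the factors.

\begin{lemma}\label{factor}
For each $\eps\in(0,1)$, there are $E\in\mathcal T$ and bounded maps $F:X\to E$ and $G:X\to E^*$ such that
$$|\langle G(x),F(y)\rangle-\kappa(x,y)|\leq\eps,\quad\text{for all }x,y\in X.$$
\end{lemma}

\begin{proof}
Let $D_n$ be the finite set of multiples of $\eps2^{-n}$ in $(0,3]$. Put
$$E_n=\ell_\infty(\{1,\ldots,n\}\times D_n\times D_n),\qquad E=(\oplus_nE_n)_{T^*}.$$
Using the factorization \eqref{loz}, define $F(y)_n\in E_n$ by
$$F(y)_n(i,a,b)=\chi_i(y)\min\Big\{\frac ab,\ \frac{\psi_i(y)_n}{b},\ \frac{u(\psi_i(y))_n}{\eps}\Big\}.$$
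Then $\|F(y)_n\|\leq\eps^{-1}\max\{u(\psi_i(y))_n\mid\chi_i(y)>0\}$. By \eqref{active} and Lemma \ref{location}, this maximum involves at most $n(y)$ vectors of $B_{T^*}$, all supported in $(n(y),\infty)$. So \eqref{tsirelson} gives $F(y)\in E$ and $\|F(y)\|\leq C_T/\eps$.

Given $x$, let $i=i(x)$ and $p=\psi_i(x)$. Pick $a_n,b_n\in D_n$ with
$$p_n<a_n\leq p_n+\eps2^{-n},\qquad v(p)_n<b_n\leq v(p)_n+\eps2^{-n},$$
and put $\langle G(x),e\rangle=\sum_{n\geq i}b_n\,e_n(i,a_n,b_n)$, for $e=(e_n)_n\in E$. Then $\|G(x)\|\leq\|(b_n)_n\|_T\leq3$.

If $\chi_i(y)=0$, both $\langle G(x),F(y)\rangle$ and $\kappa(x,y)$ vanish. Otherwise, $p'=\psi_i(y)$ is supported in $(i,\infty)$, so
$$\langle G(x),F(y)\rangle=\chi_i(y)\sum_n\min\{a_n,\ p'_n,\ \eps^{-1}b_nu(p')_n\}.$$
The $n$-th term of this sum is at most $\min\{p_n,p_n'\}+\eps2^{-n}$. On the other hand,
$$\min\{p_n,p'_n\}\leq\sqrt{v(p)_nu(p')_n\cdot u(p)_nv(p')_n}\leq\frac1\eps\,v(p)_nu(p')_n+\frac\eps4\,u(p)_nv(p')_n,$$
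so the $n$-th term is at least $\min\{p_n,p'_n\}-\frac\eps4u(p)_nv(p')_n$. Since $\sum_nu(p)_nv(p')_n\leq2$, the estimate follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Ttarget}]
Fix $j\in\N$, and apply Lemma \ref{factor} with $\eps=4^{-j}$. Pick $\eta>0$ with $\eta\diam F(X)\leq\eps$, and let $Y_j$ be $E$ with the equivalent norm
$$\|e\|_j=\sup_{x\in X}|\langle G(x),e\rangle|+\eta\|e\|.$$
Pick $\delta_j>0$ such that $|\kappa(x,y)-\kappa(x,y')|\leq\eps$ for all $x$, whenever $\|y-y'\|\leq\delta_j$. For such $y$ and $y'$, we have $\|F(y)-F(y')\|_j\leq4\eps$. If $\|y-y'\|\geq7$, testing against $G(y)$ gives $\|F(y)-F(y')\|_j\geq1-2\eps\geq1/2$.

Let $\varphi_j(x)=2^j(F(\delta_jx)-F(0))\in Y_j$. By \eqref{chain},
$$\omega_{\varphi_j}(t)\leq4\cdot2^{-j}(1+t)\qquad\text{and}\qquad\rho_{\varphi_j}(7/\delta_j)\geq2^{j-1}.$$
As $\varphi_j(0)=0$, the map $\varphi=(\varphi_j)_j$ takes values in $(\oplus_jY_j)_{T^*}$. It satisfies $\omega_\varphi(t)\leq4(1+t)$ and $\rho_\varphi(t)\to\infty$.
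\end{proof}

\section{Uniformly continuous maps into Tsirelson sums.}\label{secTsirelson}

Baudier, Lancien and Schlumprecht proved that Lipschitz maps from infinite Hamming graphs into $T^*$ concentrate (see \cite{BLS}); for $T^*$-sums, see \cite{BLMS}. We need a version of this which holds for arbitrary means. It concerns only the tail of the map, and so it assumes nothing about the summands.

\begin{lemma}\label{tail}
Let $Y=(\oplus_jY_j)_{T^*}$, and let $\E_i$ be a mean on a set $S_i$, for $i\leq k$. Let $h:S_1\times\cdots\times S_k\to Y$ be bounded, and assume that $\|h(s)-h(s')\|\leq a$ whenever $s$ and $s'$ differ in at most one coordinate. Then
$$\E_1\cdots\E_k\big(\|R_Nh\|-C_Ta\big)_+\longrightarrow0,\quad\text{as }N\to\infty.$$
\end{lemma}

\begin{proof}
We first observe that, for any mean $\E$ on any set, and any bounded map $g$ from that set into $Y$,
\begin{equation}\label{tight}
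\sup_{N'>N}\E\|P_{(N,N']}g\|\longrightarrow0,\quad\text{as }N\to\infty.
\end{equation}
Indeed, $(\|g_j\|)_j$ takes values in a closed ball $K$ of $T^*$, which is weakly compact. By the Riesz representation theorem, there is a Borel probability $\mu$ on $K$ with $\E\,\phi((\|g_j\|)_j)=\int\phi\,d\mu$, for all weakly continuous $\phi$. The function $z\mapsto\|P_{(N,N']}z\|$ is weakly continuous. So the supremum in \eqref{tight} is at most $\int\|R_Nz\|\,d\mu(z)$, which tends to $0$ by dominated convergence.

Fix $\eta>0$. By \eqref{tight}, we can choose recursively integers $k\leq N_0<N_1<\cdots<N_k$, with $N_i$ depending only on $s_1,\ldots,s_i$, such that
\begin{equation}\label{cutoffs}
\E_{i+1}\cdots\E_k\|P_{(N_i,N']}h(s)\|\leq\eta,\quad\text{for all }N'>N_i.
\end{equation}
For $i=k$, there is no mean, and this says that $\|R_{N_k}h(s)\|\leq\eta$. Let $I_i=(N_{i-1},N_i]$.

Fix $i\geq1$ and $s_1,\ldots,s_i$; this fixes the interval $I_i$. For all $s_i'\in S_i$, and all $s_{i+1},\ldots,s_k$,
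$$\big(\|P_{I_i}h(s)\|-a\big)_+\leq\|P_{I_i}h(s_1,\ldots,s_{i-1},s_i',s_{i+1},\ldots,s_k)\|.$$
Apply $\E_{i+1}\cdots\E_k$, and then $\E_i$ in the variable $s_i'$. By \eqref{cutoffs} for $i-1$, we get
$$\E_{i+1}\cdots\E_k\big(\|P_{I_i}h(s)\|-a\big)_+\leq\eta.$$
As $N_0\geq k$, inequality \eqref{tsirelson} gives, for every $s$,
$$\|R_{N_0}h(s)\|\leq C_T\max_{i\leq k}\|P_{I_i}h(s)\|+\eta\leq C_Ta+C_T\sum_{i=1}^k\big(\|P_{I_i}h(s)\|-a\big)_++\eta.$$
So the mean in the statement is at most $(C_Tk+1)\eta$, for all $N\geq N_0$.
\end{proof}

For finite dimensional summands, we recover a form of the inequality of \cite{BLS}.

\begin{cor}\label{hamming}
For each $E\in\mathcal T$, there is a constant $C_E$ with the following property. If $h:\N^k\to E$ is bounded, and changing one coordinate moves $h$ by at most $a$, then there is $e\in E$ with $\lim_{n_1}\cdots\lim_{n_k}\|h(n_1,\ldots,n_k)-e\|\leq C_Ea$.
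\end{cor}

\begin{proof}
We may assume that $a>0$, and that $E=(\oplus_nE_n)_{T^*}$ with $\dim E_n<\infty$. By Lemma \ref{tail}, the iterated limit of $\|R_Nh\|$ is at most $(C_T+1)a$, for some $N$. Let $e$ be the iterated limit of $P_Nh$, which exists in norm.
\end{proof}

By a \emph{test sequence} in $X$ we mean sets $S_m$, means $\E^m$ on $S_m$, and maps $\xi_m^0,\xi_m^1:S_m\to B_X$, for $m\in\N$. Given $k\in\N$, consider the mean
$$\M_k=\lim_{m_1}\cdots\lim_{m_k}\E^{m_1}_{w_1}\cdots\E^{m_k}_{w_k}$$
on the set of all $(m_1,\ldots,m_k,w_1,\ldots,w_k)$ with $w_i\in S_{m_i}$. For $\lambda\in(0,1]$ and $\sigma\in\{0,1\}^k$, we define on this set the functions
$$x_\sigma=\lambda\sum_{i=1}^k\xi_{m_i}^{\sigma_i}(w_i),\qquad
\Delta_k=\max_\pm\Big\|\sum_{i=1}^k\pm\big(\xi^0_{m_i}(w_i)-\xi^1_{m_i}(w_i)\big)\Big\|,$$
and we put $\Lambda_k=\M_k\Delta_k$. We say that a map $f$ from $X$ into a sum is \emph{coordinatewise blind} to the test sequence if
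$$\M_k\|f_j(x_\sigma)-f_j(x_\tau)\|=0,\quad\text{for all }j,k\in\N,\ \lambda\in(0,1],\ \sigma,\tau\in\{0,1\}^k.$$

\begin{prop}\label{cubes}
Let $f:X\to(\oplus_jY_j)_{T^*}$ be uniformly continuous and coordinatewise blind to a test sequence. Then, for all $k$ and $\lambda$,
\begin{equation}\label{cubeestimate}
\M_k\Big(\max_{\sigma,\tau}\|f(x_\sigma)-f(x_\tau)\|-2C_T\,\omega_f(2\lambda)\Big)_+=0.
\end{equation}
If $f$ is also uncollapsed, then $\sup_k\Lambda_k<\infty$.
\end{prop}

\begin{proof}
Let $\E$ be a mean on $S=\prod_mS_m$ with marginals $\E^m$ (see Subsection \ref{means}). Writing $w_i=W_i(m_i)$ with $W_i\in S$, we can compute $\M_k$ as the iterated mean $\lim_{m_1}\cdots\lim_{m_k}\E_{W_1}\cdots\E_{W_k}$ on $\N^k\times S^k$. Changing one of these $2k$ variables moves $x_\sigma$ by at most $2\lambda$, and $f(x_\sigma)$ is bounded by \eqref{chain}. So Lemma \ref{tail} applies to each $f(x_\sigma)$, with $a=\omega_f(2\lambda)$. For every $N$,
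\begin{align*}
\big(\|f(x_\sigma)-f(x_\tau)\|-2C_Ta\big)_+\leq{}&\sum_{j\leq N}\|f_j(x_\sigma)-f_j(x_\tau)\|\\
&+\big(\|R_Nf(x_\sigma)\|-C_Ta\big)_++\big(\|R_Nf(x_\tau)\|-C_Ta\big)_+.
\end{align*}
Applying $\M_k$, letting $N\to\infty$, and summing over $\sigma$ and $\tau$, we get \eqref{cubeestimate}.

Assume that $\rho_f(t)>0$, and fix $\lambda$ with $2C_T\omega_f(2\lambda)\leq\rho_f(t)/2$. On the set where $\lambda\Delta_k\geq t$, the function in \eqref{cubeestimate} is at least $\rho_f(t)/2$. So the indicator of this set has mean zero. As $\Delta_k$ is bounded, $\Lambda_k\leq t/\lambda$, for all $k$.
\end{proof}

We first apply this to the targets of Proposition \ref{Ttarget}.

\begin{prop}\label{noT}
Let $X$ be infinite dimensional and of finite cotype, and let $Y_j\in\mathcal T$ for all $j$. Then every uniformly continuous $g:B_X\to(\oplus_jY_j)_{T^*}$ satisfies $\rho_g(1/4)=0$.
\end{prop}

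\begin{proof}
Let $(y_n)_n$ be a $1$-separated sequence in $B_X$. On $c_{00}$, with unit vector basis $(e_i)_i$, define the seminorm
$$\Big|\sum_{i\leq r}a_ie_i\Big|=\lim_{n_1}\cdots\lim_{n_r}\Big\|\sum_{i\leq r}a_iy_{n_i}\Big\|.$$
It satisfies \eqref{cotype}, and it does not change when zeros are inserted between the coefficients. Let $d_i=e_{2i-1}-e_{2i}$, so $|d_i|\geq1$. As observed by Brunel and Sucheston (see \cite{BS}), deleting a term from $\sum_ia_id_i$ does not increase its seminorm. Indeed, after making room, the difference in question can be put in $L$ consecutive positions, and the average of these $L$ copies telescopes to a vector of seminorm at most $2/L$. Hence, changing signs multiplies $|\sum_ia_id_i|$ by at most $2$, and \eqref{cotype} gives $c_m:=|d_1+\cdots+d_m|\geq cm^{1/q}/2$.

For $\bar n\in\N^{2m}$, let
$$\zeta_m(\bar n)=\rad\Big(\frac1{2c_m}\sum_{i=1}^m(y_{n_{2i-1}}-y_{n_{2i}})\Big).$$
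Changing one coordinate moves $\zeta_m$ by at most $2/c_m$. The norm of the vector in parentheses has iterated limit $1/2$, so $\rad$ has no effect on iterated limits. Let $S_m=\N^{2m}\times\N^{2m}$, let $\E^m$ be the iterated limit in these $4m$ variables, and put $\xi_m^0(\bar n,\bar n')=\zeta_m(\bar n)$ and $\xi^1_m(\bar n,\bar n')=\zeta_m(\bar n')$.

We claim that $f=g\circ\rad$ is coordinatewise blind to this test sequence. Fix $j,k,\lambda$ and $m_1,\ldots,m_k$. Apply Corollary \ref{hamming} to the function $f_j(\lambda\sum_i\zeta_{m_i}(\bar n^i))$ of $2m_1+\cdots+2m_k$ integers, and let $e\in Y_j$ be the resulting vector. For each $\sigma$, deleting the limits over the unused variables gives
$$\E^{m_1}\cdots\E^{m_k}\|f_j(x_\sigma)-e\|\leq C_{Y_j}\,\omega_f\big(2/\min_ic_{m_i}\big).$$
The vector $e$ does not depend on $\sigma$, and the right side has iterated limit $0$ in $m_1,\ldots,m_k$. This proves the claim.

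For fixed $m_1,\ldots,m_k$, the limits of the norms of linear combinations of the vectors $\xi^0_{m_i}(w_i)$ and $\xi^1_{m_i}(w_i)$ are the seminorms of the same combinations of $2k$ disjoint blocks of $(d_i)_i$, each of seminorm $1/2$. Therefore $\mu_k=\M_k\|\sum_i\xi^{\sigma_i}_{m_i}(w_i)\|$ does not depend on $\sigma$, and
$$\M_k\Big\|\sum_{i=1}^k\big(\xi^0_{m_i}(w_i)-\xi^1_{m_i}(w_i)\big)\Big\|\geq\mu_k\geq ck^{1/q}/4.$$
For large $k$, take $\lambda=1/(2\mu_k)$, $x=x_{(0,\ldots,0)}$ and $x'=x_{(1,\ldots,1)}$. Then $\M_k\|x\|=\M_k\|x'\|=1/2$ and $\M_k\|x-x'\|\geq1/2$. Here $\M_k$ is a limit along an ultrafilter. So, by \eqref{cubeestimate}, there is a value of the variables for which $x,x'\in B_X$, $\|x-x'\|\geq1/4$, and
$$\|g(x)-g(x')\|\leq2C_T\,\omega_f(1/\mu_k)+1/k.$$
Letting $k\to\infty$ finishes the proof.
\end{proof}

For the targets of Proposition \ref{ell1target}, we get test sequences from Poincar\'e inequalities. The next lemma is the uniform analogue of a duality argument of Ostrovskii and Tessera (see \cite{Os1} and \cite{T}).

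\begin{lemma}\label{duality}
Let $X$ be separable, and assume that $B_X$ does not uniformly embed into $\ell_2$. There is $\theta>0$ with the following property. For every nondecreasing $\omega:[0,\infty)\to[0,\infty)$ which tends to $0$ at $0$, and every $\eta>0$, there is a finitely supported probability $\nu$ on $\{(x,y)\in B_X^2\mid\|x-y\|\geq\theta\}$ such that
$$\int\|h(x)-h(y)\|_1\,d\nu(x,y)\leq\eta,\quad\text{for all $h:B_X\to\ell_1$ with $\omega_h\leq\omega$.}$$
\end{lemma}

\begin{proof}
Assume that, for each $n$, the property fails for $\theta=1/n$, with witnesses $\omega_n$ and $\eta_n$. The functions $\|h(x)-h(y)\|_1$ on $B_X^2$, with $\omega_h\leq\omega_n$, form a convex set, since $\ell_1\oplus_1\ell_1$ is isometric to $\ell_1$. Its pointwise closure $\mathcal D_n$ is convex and compact. By the minimax theorem, for each finite set of pairs at distance at least $1/n$, some element of $\mathcal D_n$ is at least $\eta_n$ on that set. By compactness, some $D_n\in\mathcal D_n$ is at least $\eta_n$ on all such pairs. Also, $D_n(x,y)\leq\omega_n(\|x-y\|)$. The function
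$$D=\sum_n\frac{D_n}{2^n(1+\omega_n(2))}$$
is of negative type, say $D(x,y)=\|\varphi(x)-\varphi(y)\|^2$. Then $\varphi$ is a uniform embedding of $B_X$ into a Hilbert space, with separable range. This is a contradiction.
\end{proof}

If $X$ does not have finite cotype, we fix sets $V_m$ as in Lemma \ref{expanders}. The \emph{expander test sequence} consists of the sets $S_m=V_m\times V_m$, with the uniform means and the two coordinate projections.

\begin{prop}\label{noell1}
Let $X$ be separable, and let each $Y_j$ be isomorphic to a subspace of $\ell_1$. Assume that one of the following holds.
\begin{enumerate}[(a)]
\item $X$ has finite cotype, and $B_X$ does not uniformly embed into $\ell_2$.
\item $X$ does not have finite cotype, and $\sup_k\Lambda_k=\infty$ for the expander test sequence.
\end{enumerate}
Then no uniformly continuous map $f:X\to(\oplus_jY_j)_{T^*}$ is uncollapsed.
\end{prop}

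\begin{proof}
In case (a), let $\nu_m$ be given by Lemma \ref{duality} for $\omega=\omega_f$ and $\eta=1/m$. Let $S_m$ be its support, $\E^m$ the integral against $\nu_m$, and $\xi^0_m,\xi^1_m$ the coordinate projections. By \eqref{cotype}, $\Lambda_k\geq c\theta k^{1/q}$. In case (b), use the expander test sequence. In both cases, $\sup_k\Lambda_k=\infty$, the sets $S_m$ are finite, and there are numbers $\eta_m\to0$ such that
$$\E^m\|h\circ\xi_m^0-h\circ\xi_m^1\|_1\leq\eta_m,\quad\text{for all $h:B_X\to\ell_1$ with $\omega_h\leq\omega_f$.}$$

Pick linear maps $J_j:Y_j\to\ell_1$ and constants $C_j$ with $\|y\|/C_j\leq\|J_jy\|_1\leq\|y\|$. For $b\in X$ and $\lambda\in(0,1]$, the map $h(x)=J_jf_j(b+\lambda x)$ satisfies $\omega_h\leq\omega_f$. So, if $\sigma$ and $\tau$ differ only in the $i$-th coordinate, averaging over $w_i$ first gives
$$\E^{m_1}\cdots\E^{m_k}\|f_j(x_\sigma)-f_j(x_\tau)\|\leq C_j\eta_{m_i}.$$
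By the triangle inequality, $f$ is coordinatewise blind to the test sequence. Proposition \ref{cubes} shows that $f$ is not uncollapsed.
\end{proof}

\section{Uniformly continuous maps into $\ell_1$-sums.}\label{secell1}

It remains to treat the spaces, such as $c_0$, for which the expander test sequence has bounded $\Lambda_k$. For those, we use an $\ell_1$-sum, and we replace Lemma \ref{tail} by Kalton's interlacing argument (see \cite{Ka2}). We then prove the negative results stated in the introduction.

\begin{prop}\label{stairs}
Assume that $X$ does not have finite cotype, and that $\Lambda=\sup_k\Lambda_k<\infty$ for the expander test sequence. Let each $Y_j$ be isomorphic to a subspace of $\ell_1$, and let $f:X\to(\oplus_jY_j)_{\ell_1}$ be uniformly continuous. Then, for each $\eps>0$, there are $x,y\in X$ with
$$\|x-y\|\geq1/2\qquad\text{and}\qquad\|f(x)-f(y)\|\leq10\eps.$$
Moreover, $x$ and $y$ are both of the form $\sum_{i\leq r}a_iv_i$, with $a_i\in[0,1]$, $v_i\in V_{m_i}$, and $m_1<\cdots<m_r$.
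\end{prop}

\begin{proof}
Let $a\in c_{00}$ be supported in $[1,r]$, and let $\bar m\in\N^r$. Consider the random vector $x(a)=\sum_{i\leq r}a_iv_i$, where the $v_i$ are independent and $v_i$ is uniformly distributed on $V_{m_i}$. We write $\E$ for the expectation, and $\Lim$ for $\lim_{m_1}\cdots\lim_{m_r}$. The limits below do not change when $r$ is increased. As each $V_m$ has barycenter $0$, Jensen's inequality and convexity give, for independent copies $v_i'$ of the $v_i$,
$$\Lim\E\|x(a)\|\leq\Lim\E\Big\|\sum_{i\leq r}a_i(v_i-v_i')\Big\|\leq\Lambda\|a\|_\infty.$$
Put
$$g(a,\bar m)=\big(\E\|f_j(x(a))\|\big)_j\in\ell_1,\qquad D(a,a')=\Lim\|g(a,\bar m)-g(a',\bar m)\|_1.$$
Fix $\delta>0$ with $2\omega_f(\delta)<\eps$. By \eqref{chain},
\begin{equation}\label{Dbound}
D(a,a')\leq\Lim\E\|f(x(a))-f(x(a'))\|\leq\omega_f(\delta)\big(1+\Lambda\|a-a'\|_\infty/\delta\big).
\end{equation}
The function $D$ is of negative type, say $D(a,a')=\|\varphi(a)-\varphi(a')\|^2$.

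Fix an integer $k\geq\Lambda/\delta$. For $\bar n\in\N^k$, let $a(\bar n)=\frac1k\sum_{i\leq k}\mathbf 1_{[1,n_i]}$. By \eqref{Dbound}, the map $\bar n\mapsto\varphi(a(\bar n))$ is bounded; let $\bar\varphi$ be its iterated weak limit. The inner product is weakly continuous in each variable. So the iterated limit of $D(a(\bar n),a(\bar n'))$ equals
$$2\lim_{n_1}\cdots\lim_{n_k}\|\varphi(a(\bar n))\|^2-2\|\bar\varphi\|^2,$$
both for the order $n_1,n_1',\ldots,n_k,n_k'$ and for the order $n_1,\ldots,n_k,n_1',\ldots,n_k'$. If $n_1<n_1'<\cdots<n_k<n_k'$, then $\|a(\bar n)-a(\bar n')\|_\infty\leq1/k$, so the first limit is at most $2\omega_f(\delta)<\eps$. Hence, so is the second. We can therefore fix $n_1<\cdots<n_k<n_1'<\cdots<n_k'$ such that $a=a(\bar n)$ and $a'=a(\bar n')$ satisfy $D(a,a')<\eps$. Let $p=n_k$ and $r=n_k'$. Notice that $a$ is supported in $[1,p]$, while $a'_{p+1}=1$.

Choose $m_1<\cdots<m_p$ such that
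$$\lim_{m_{p+1}}\cdots\lim_{m_r}\|g(a,\bar m)-g(a',\bar m)\|_1<\eps.$$
The vector $g(a,\bar m)$ is now determined, so we can fix $N$ with $\|R_Ng(a,\bar m)\|_1<\eps$. The sum of $Y_1,\ldots,Y_N$ embeds linearly into $\ell_1$ with some distortion $C_N$. Finally, choose $m_p<m_{p+1}<\cdots<m_r$ such that
$$C_0C_N\,\omega_f(1/m_{p+1})<\eps\qquad\text{and}\qquad\|g(a,\bar m)-g(a',\bar m)\|_1<\eps.$$

Let $x=x(a')$, and let $y$ be obtained from $x$ by replacing $v_{p+1}$ with $v'_{p+1}$. As the target is an $\ell_1$-sum,
$$\E\|R_Nf(x)\|=\E\|R_Nf(y)\|=\|R_Ng(a',\bar m)\|_1<2\eps.$$
Conditioning on the $v_i$ with $i\neq p+1$, and using \eqref{poincare}, we get $\E\|P_Nf(x)-P_Nf(y)\|<\eps$. So $\E\|f(x)-f(y)\|<5\eps$. Since $\|x-y\|=\|v_{p+1}-v'_{p+1}\|\geq1/2$ with probability at least $1/2$, some outcome has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Dilating the domain, we see that it is enough to find $Y$ and one $t>0$ such that $X$ coarsely embeds into $Y$, and $\rho_f(t)=0$ for all uniformly continuous $f:X\to Y$.

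If $B_X$ uniformly embeds into $\ell_2$, then $X$ has finite cotype, and the space given by Proposition \ref{Ttarget} works, by Proposition \ref{noT}. Otherwise, let $(Y_j)_j$ be given by Proposition \ref{ell1target}. If condition (a) or (b) of Proposition \ref{noell1} holds, take $Y=(\oplus_jY_j)_{T^*}$. In the remaining case, $X$ satisfies the hypotheses of Proposition \ref{stairs}, and we take $Y=(\oplus_jY_j)_{\ell_1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{balls}]
(i) The space given by Proposition \ref{Ttarget} is separable and reflexive, and Proposition \ref{noT} applies to it. The spaces $\ell_p$ and $L_p$ satisfy the hypothesis because of the Mazur maps (see \cite{BL}, Chapter 9).

(ii) The space $\mathcal F(N)$ contains $N$ isometrically, so $c_0$ coarse Lipschitz embeds into it. Kalton proved that $\mathcal F(N)$ isomorphically embeds into the $\ell_1$-sum of the free spaces over countably many balls of $N$, and that the free space over a countable, bounded, uniformly discrete space is finite dimensional or isomorphic to $\ell_1$ (see \cite{Ka1}, Propositions 4.3 and 4.4). So it is enough to show that $B_{c_0}$ does not uniformly embed into $Y=(\oplus_jY_j)_{\ell_1}$, whenever each $Y_j$ is isomorphic to a subspace of $\ell_1$.

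Take the sets $V_m\subset B_{c_0}$ disjointly supported. Then $\Lambda_k\leq2$ for all $k$, and the points $x,y$ in Proposition \ref{stairs} lie in $B_{c_0}$. If $g:B_{c_0}\to Y$ is uniformly continuous, that proposition, applied to $g\circ\rad$, gives $\rho_g(1/2)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{equiv}]
Proposition \ref{ell1target} gives an $\ell_1$-sum $Y$ of spaces isomorphic to $\ell_1$, and a bounded linear surjection $Q:Y\to c_0$ with a coarse right inverse. By Theorem 1.7 of \cite{Br}, such a map has a right inverse $\varphi$ which is coarse and continuous. Let $X=\operatorname{Ker}(Q)\oplus c_0$. The map $(w,z)\mapsto w+\varphi(z)$ from $X$ onto $Y$, and its inverse $y\mapsto(y-\varphi(Qy),Qy)$, are coarse and continuous. By the previous proof, $B_{c_0}$ does not uniformly embed into $Y$, so neither does $B_X$.
\end{proof}

The other implication in Problem \ref{mainproblem} is not affected by these examples. By Rosendal's theorem, a counterexample to it would need a target which does not contain its square.

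\begin{problem}\label{probconverse}
If a Banach space $X$ uniformly embeds into a Banach space $Y$, must $X$ coarsely embed into $Y$?
\end{problem}

\section{Coarse maps into superreflexive spaces.}\label{secsuper}

In this section, we smooth a coarse map by taking penalized Chebyshev centers of the images of balls. The use of Chebyshev centers to build uniformly continuous maps into uniformly convex spaces is classical (see \cite{BL}, Chapter 1).

\begin{proof}[Proof of Theorem \ref{super}]
Let $f:(M,d)\to Y$ be coarse, with $Y$ superreflexive. By Pisier's renorming theorem (see \cite{P}), we may assume that, for some $q\geq2$ and $c>0$,
$$\Big\|\frac{y+y'}2\Big\|^q+c\|y-y'\|^q\leq\frac{\|y\|^q+\|y'\|^q}2,\quad\text{for all }y,y'\in Y.$$
Multiplying $f$ by a constant, we may also assume that $\omega_f(2)\leq1$. Let $K=2^{q+1}$. For $x\in M$ and $y\in Y$, put
$$\Phi_x(y)=\sup\{\|y-f(z)\|^q-Kd(x,z)\mid d(x,z)\leq1\}.$$
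The function $\Phi_x$ is finite and lower semicontinuous, $\Phi_x(y)\geq\|y-f(x)\|^q\geq0$, and
$$\Phi_x\Big(\frac{y+y'}2\Big)+c\|y-y'\|^q\leq\frac{\Phi_x(y)+\Phi_x(y')}2.$$
So minimizing sequences are Cauchy, $\Phi_x$ attains its minimum at a point $F(x)$, and
\begin{equation}\label{growth}
\Phi_x(y)-\Phi_x(F(x))\geq2c\|y-F(x)\|^q,\quad\text{for all }y\in Y.
\end{equation}
As $\|F(x)-f(x)\|^q\leq\Phi_x(F(x))\leq\Phi_x(f(x))\leq1$, the map $F$ is within distance $1$ of $f$.

Let $d(x,x')=t\leq1/2$ and $y\in\{F(x),F(x')\}$. If $d(x,z)\leq1$, then $\|y-f(z)\|\leq2$. So the terms with $d(x,z)>1/2$ in the definition of $\Phi_x(y)$ are negative, and can be discarded. The other terms have $d(x',z)\leq1$, so they are at most $\Phi_{x'}(y)+Kt$. By symmetry, $|\Phi_x(y)-\Phi_{x'}(y)|\leq Kt$. Adding \eqref{growth} for $(x,F(x'))$ and for $(x',F(x))$, we get
$$4c\|F(x)-F(x')\|^q\leq2Kt.$$
Hence $F$ is uniformly continuous.
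\end{proof}

\begin{proof}[Proof of Corollary \ref{supercor}]
By Theorem \ref{super}, either kind of embedding yields an uncollapsed uniformly continuous map $X\to Y$. Rosendal's theorem, quoted in the introduction, then gives a strong embedding. A minimal space contains an unconditional basic sequence (see the proof of Theorem 1.2(i) in \cite{Br}). Splitting that sequence into two infinite parts shows that the space contains its square.
\end{proof}

This answers the question about minimal targets in Problem 5.3 of \cite{Br} in the superreflexive case only.

\begin{problem}\label{probminimal}
Let $Y$ be a minimal space which is not superreflexive, for instance $T^*$. Does every Banach space which coarsely embeds into $Y$ also uniformly embed into $Y$?
\end{problem}

\section{Coarse embeddings with uniformly continuous inverse.}\label{secinverse}

In \cite{Br}, the scales are kept apart by placing them in different copies of $Y$. To prove Theorem \ref{inverse}, we instead perturb the map one scale at a time inside a single copy. This works because the constant in the next lemma does not depend on $\delta$.

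\begin{lemma}\label{onescale}
Let $(M,d)$ be separable, $Y$ infinite dimensional, $f:M\to Y$ continuous, and $\eps,\delta>0$. There is a continuous $F:M\to Y$ with $\sup_x\|F(x)-f(x)\|\leq\eps$ and $\rho_F(\delta)\geq\eps/72$.
\end{lemma}

\begin{proof}
By homogeneity, we may assume that $\eps=3$. The metric $d'(x,y)=2d(x,y)/\delta+\|f(x)-f(y)\|$ induces the topology of $M$. We use a standard construction of a locally finite partition of unity. Let $(x_i)_i$ be dense, and put
$$b_i(x)=2^{-i}(1-d'(x,x_i))_+,\quad b=\sup_ib_i,\quad q_i=(b_i-b/2)_+,\quad H=1-\log_2b.$$
These functions are continuous, $0<b\leq1/2$, and at each point some $q_i$ is positive. If $q_i(x)>0$, then $d'(x,x_i)<1$ and $i<H(x)$. So the maps
$$f_0(x)=\frac{\sum_iq_i(x)f(x_i)}{\sum_iq_i(x)}\in Y,\qquad p(x)=\frac{(q_i(x))_i}{\|(q_i(x))_i\|_2}\in\ell_2$$
are continuous, and $\|f_0(x)-f(x)\|\leq1$. If $d(x,y)\geq\delta$, then $p(x)$ and $p(y)$ have disjoint supports.

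We choose linear maps $U_n:\ell_2^n\to Y$ recursively. Let $Z_n$ be the finite dimensional space spanned by $f(x_1),\ldots,f(x_n)$ and the ranges of $U_1,\ldots,U_{n-1}$. There is a finite codimensional subspace $W\subset Y$ with $\|z\|\leq2\|z+w\|$, and hence $\|w\|\leq3\|z+w\|$, for all $z\in Z_n$ and $w\in W$. By Dvoretzky's theorem in $W$, we can pick $U_n$ with
$$\|U_n\|\leq2\qquad\text{and}\qquad\dist(U_na,Z_n)\geq\|a\|_2/3,\quad\text{for all }a\in\ell_2^n.$$

Let $\lambda_n(x)=(1-|H(x)-n|)_+$. These functions form a locally finite partition of unity, and $\lambda_n(x)p(x)\in\ell_2^n$. The map
$$F(x)=f_0(x)+\sum_nU_n(\lambda_n(x)p(x))$$
is continuous, and it is within distance $3$ of $f$.

Let $d(x,y)\geq\delta$, and put $t=\|F(x)-F(y)\|$. We may assume that $H(y)\leq H(x)$; let $n$ be the integer part of $H(x)$. The vectors $a_l=\lambda_l(x)p(x)-\lambda_l(y)p(y)$ satisfy $\|a_l\|_2\geq\lambda_l(x)$, and
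$$F(x)-F(y)\in Z_n+U_na_n+U_{n+1}a_{n+1}.$$
Taking the distance to $Z_{n+1}$ gives $\|a_{n+1}\|_2\leq3t$. Taking the distance to $Z_n$ then gives $\|a_n\|_2\leq3(t+6t)=21t$. So $1=\lambda_n(x)+\lambda_{n+1}(x)\leq24t$, that is, $t\geq\eps/72$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inverse}]
A coarse map $M\to Y$ is at bounded distance from a continuous map $F_0$ (see \cite{Br}, Theorem 1.4). Let $\beta=1/289$. For $n\geq1$, let $F_n$ be obtained from $F_{n-1}$ by Lemma \ref{onescale}, with $\eps=144\beta^{n-1}$ and $\delta=\beta^n$. The maps $F_n$ converge uniformly to a continuous map $F$, and
$$\sup_x\|F(x)-F_n(x)\|\leq\frac{144\beta^n}{1-\beta}=\frac{\beta^{n-1}}2,\quad\text{for all }n\geq0.$$
In particular, $F$ is at bounded distance from $F_0$. Given $x\neq y$, let $n\geq1$ be the least integer with $\beta^n\leq d(x,y)$. Then
\[\|F(x)-F(y)\|\geq2\beta^{n-1}-\beta^{n-1}\geq\min\{1,d(x,y)\}.\qedhere\]
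\end{proof}

\end{document}
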